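\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\Met}{{{\cal M}et}}
\newcommand{\Diff}{{{\cal D}iff}}
\newcommand{\Emb}{{\rm Emb}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\inter}{{\rm int}\,}
\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{kor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}

\title{Higher analytic torsion classes of diffeomorphism groups in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
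\maketitle

\begin{abstract}
Let $M$ be a closed oriented manifold of odd dimension with an acyclic flat
hermitean vector bundle $F$. Bunke used the Bismut--Lott torsion to define
continuous cohomology classes $\cT_{2j}$ of the identity component of the
diffeomorphism group of $M$, and he computed $\cT_2$ for the circle.
We prove that for every $M$ of dimension at least five and every $F$ the classes
$\cT_4,\cT_8,\cT_{12},\dots$ are algebraically independent, even in the cohomology of
the discrete group. This fails in dimensions one and three.
If the character of $F$ takes a non-real value on an element of finite order, then
all $\cT_{2j}$, $j\ge1$, are algebraically independent.
The associated Lie algebra classes always vanish in positive degree.
We also show that for every odd $n\ge5$ and every $k\ge1$ the torsion detects a
bundle of $n$-discs over $S^{4k}$ with trivialised boundary.
\end{abstract}

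\tableofcontents

\section{The classes $\cT_{2j}$}\label{classes}

Throughout, $M$ is a closed connected oriented manifold of odd dimension $n$, and
$F\to M$ is a flat hermitean vector bundle of positive rank. We write $\cF$ for its sheaf
of parallel sections and $\chi_F:\pi_1(M)\to\C$ for the character of its holonomy.
We assume that $H^*(M,\cF)=0$. Let $G:=\Diff(M)^0$ be the identity component of
the diffeomorphism group, $G^\delta$ the same group with the discrete topology, and
$\cX(M)$ the Lie algebra of vector fields. The group $G$ acts on the convex set
$\Met(M)$ of Riemannian metrics by $w(f)g:=(f^{-1})^*g$.

We recall the construction of Bunke \cite{bunke97}, Sec.~1--3.
The bundle $\Met(M)\times M\to\Met(M)$ has a tautological vertical metric.
Its Bismut--Lott torsion form $T=T_0+T_2+\dots$ is closed and $G$-invariant.
Fix $g_0\in\Met(M)$. Integration of $T_{2j}$ over the affine simplex with vertices
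$w(f_0)g_0,\dots,w(f_{2j})g_0$ gives a smooth homogeneous cocycle on $G$, and hence classes
$$\cT_{2j}(M,\cF)\in H^{2j}_c(G,\R)\ ,\qquad
\cT^\delta_{2j}(M,\cF)\in H^{2j}(G^\delta,\R)\ .$$
Differentiation at the identity defines a map $\cD_*:H^*_c(G,\R)\to H^*(\cX(M),\R)$ to
continuous Lie algebra cohomology.

\begin{ddd}
Let $J(\cF)$ be the set of all positive integers if $\chi_F(\gamma)\notin\R$ for some
$\gamma\in\pi_1(M)$ of finite order. Otherwise let $J(\cF)$ be the set of positive even
integers.
\end{ddd}

\begin{theorem}\label{main}
If $n\ge5$, then the classes $\cT^\delta_{2j}(M,\cF)$, $j\in J(\cF)$, are algebraically
independent over $\R$. Consequently so are the continuous classes
$\cT_{2j}(M,\cF)$, $j\in J(\cF)$. In particular $\cT_{4k}(M,\cF)\not=0$ for all $k\ge1$.
\end{theorem}

\begin{theorem}\label{lie}
For every odd $n$ and every $j\ge1$ we have $\cD_*\cT_{2j}(M,\cF)=0$.
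\end{theorem}

For the circle with non-real holonomy, the non-triviality of $\cT_2$ and the vanishing of
$\cD_*\cT_2$ are the results of \cite{bunke97}, Sec.~4.
Theorem \ref{lie} answers the question in item 4 of \cite{bunke97}, Sec.~5.
The other cases of non-triviality known to us all come from actions of Lie groups on $M$,
and we discuss them in Section \ref{remarks}. Theorem \ref{main} assumes no such action.

\begin{kor}
Let $n\ge5$, $j\ge1$, and let $\pi_1(M)$ be finite. Then $\cT_{2j}(M,\cF)=0$ if and only if
$j$ is odd and $\chi_F$ is real.
\end{kor}
\proof
The form $T_{2j}$ is real, and it is $(2\pi i)^{-j}$ times an integral of supertraces which
are conjugated when $F$ is replaced by $\bar F$. This replacement therefore multiplies
$T_{2j}$ by $(-1)^j$. If $\chi_F$ is real, then $F\cong\bar F$, so $T_{2j}=0$ for odd $j$.
The remaining cases are covered by Theorem \ref{main}. \hB

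To prove Theorem \ref{main} we modify the trivial $M$-bundle over $\C P^N$ by a surgery along
a family of torus knot complements. The main point is that this family can be embedded
fibrewise in $M$ however large $N$ is compared with $n$ (Proposition \ref{embed}).

\section{The class $\tau$}

Let $E\to B$ be a smooth bundle with closed odd-dimensional fibres, and let $F_E$ be a flat
hermitean vector bundle on $E$. A horizontal distribution and a vertical metric determine a
real even form $T(E)$ on $B$, the torsion form of \cite{bl}, Def.~3.22.
From now on we discard its component of degree zero. We keep the normalisation of
\cite{bunke97}; the other usual ones multiply the component of degree $2j$ by a non-zero
constant. We need the following properties (\cite{bl}, (3.41), (3.50), Thm.~3.23).

\begin{fact}\label{local}
\begin{enumerate}
\item The value of $T(E)$ at $y\in B$ is an integral over $t\in(0,\infty)$ of heat
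supertraces of an operator $D_t$ on the fibre $E_y$ with coefficients in $\Lambda T^*_yB$.
Given the metric and the flat bundle on $E_y$, the operator $D_t$ is an affine function of
two tensors along $E_y$: the Lie derivative of the vertical metric along horizontal lifts,
and the curvature of the horizontal distribution. If both vanish, then $T(E)=0$ at $y$.
\item We have $dT(E)=-f(H,h)$. Here $H$ is the graded flat bundle of fibrewise cohomology,
$h$ is its $L^2$-metric, and $f(H,h)$ is an odd characteristic form which vanishes for
parallel metrics.
\end{enumerate}
\end{fact}

Assume that $B$ is simply connected. Then $H$ has a parallel metric $h_0$. Let $\tilde f(E)$ be
the transgression form from $h_0$ to $h$, so that $d\tilde f(E)=f(H,h)$. The transgression between two
parallel metrics has degree zero. We put
$$\tau(E,F_E)=\sum_{j\ge1}\tau_{2j}(E,F_E):=[T(E)+\tilde f(E)]\in\bigoplus_{j\ge1}H^{2j}(B,\R)\ .$$
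Applying the construction over $B\times[0,1]$ we see that $\tau$ is independent of the
geometric data. It is natural under pull-back, additive in $F_E$, and zero for product
families. We omit $F_E$ when it is clear from the context. The product formula
\cite{bl}, Prop.~3.28, gives
\begin{equation}\label{product}
\tau(E\times S^{n-1})=2\,\tau(E)\ .
\end{equation}

\begin{lem}\label{glue}
Let $B$ be closed and simply connected. Let $A_0,A_1,A_0',A_1'$ be bundles over $B$ with
compact fibres of the same odd dimension, whose boundaries are identified with one bundle
$S\to B$. Let them carry flat hermitean bundles whose restrictions to $S$ are identified. Then
$$\tau(A_0\cup A_0')+\tau(A_1\cup A_1')=\tau(A_0\cup A_1')+\tau(A_1\cup A_0')\ .$$
\end{lem}
\proof
Choose geometric data which agree on $S$ and are products near $S$. Let $A$ be one of the
$A_i$ and $A'$ one of the $A_i'$, enlarged so that they overlap in $S\times[-1,1]$.
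The gluing theorem of Puchol, Zhang and Zhu (\cite{pzz}, main theorem) states that
$$T(A\cup A')-T(A)-T(A')+T(S\times[-1,1])+T_{MV}$$
is exact. Here absolute boundary conditions are used, and $T_{MV}$ is the torsion form of the
Mayer--Vietoris sequence with its $L^2$-metrics. With parallel metrics this sequence is a
constant complex, whose torsion form has degree zero. By the anomaly formula
\cite{bl}, Thm.~2.24, we therefore have, in positive degree and modulo exact forms,
$$T_{MV}=\tilde f(A\cup A')-\tilde f(A)-\tilde f(A')+\tilde f(S\times[-1,1])\ .$$
Put $\vartheta:=T+\tilde f$. Then $\tau(A\cup A')$ is represented by
$\vartheta(A)+\vartheta(A')-\vartheta(S\times[-1,1])$. Inserting this for the four terms
gives the assertion. \hB

Put $B_N:=\C P^N$, and let $x\in H^2(B_N,\Z)$ be the Euler class of the Hopf bundle
$S^{2N+1}\to B_N$. For $c\ge1$ the circle bundle $S_c\to B_N$ with Euler class $cx$ has fundamental
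group $\Z/c$. For a unitary matrix $u$ and $j\ge1$ we define
$$\lambda_j(u):={\rm Re}\Big(i^{-j}\sum_{\nu\ge1}\frac{{\rm tr}(u^\nu)}{\nu^{j+1}}\Big)\ .$$

\begin{lem}\label{circle}
There are constants $\kappa_j\not=0$ such that for the flat bundle on $S_c$ with
holonomy $u$ along the fibre we have $\tau_{2j}(S_c)=\kappa_j\lambda_j(u)(cx)^j$.
\end{lem}
\proof
By additivity we may assume that the rank is one. For $u\not=1$ the formula is
\cite{bl}, Cor.~4.14. For $u=1$ naturality gives $\tau_{2j}(S_c)=\mu_j(cx)^j$ with a
constant $\mu_j$. The double covering $S_1\to S_2$ identifies the de Rham complex of $S_1$ with the
sum of those of $S_2$ for $u=1$ and $u=-1$. Hence
$\mu_j=2^j(\mu_j+\kappa_j\lambda_j(-1))$. Since also
$\lambda_j(1)=2^j(\lambda_j(1)+\lambda_j(-1))$, we get $\mu_j=\kappa_j\lambda_j(1)$. \hB

\section{Group cohomology classes of $\Diff(M)^0$}

Let $E\to B$ be a smooth bundle with fibre $M$ and structure group $G$, over an arbitrary
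compact manifold. Choose a horizontal distribution and a vertical metric.
Over a bundle chart we can pull back $F$ from $M$. Over a ball contained in two charts
the two projections to $M$ are homotopic, because $G$ is connected. The two flat hermitean
bundles are thus isomorphic there, and they have the same torsion form.
So the local torsion forms fit together. The resulting form is closed, since $\cF$ is acyclic.
Its class is independent of the geometric data and natural in $B$. This defines
$$\tau_{2j}(M,\cF)\in H^{2j}(BG,\R)\ .$$
If $B$ is simply connected and $E$ carries a flat hermitean bundle $F_E$ which restricts to
$F$ on a fibre, then $\tau_{2j}(M,\cF)$ pulls back to $\tau_{2j}(E,F_E)$.

\begin{lem}\label{compare}
The pull-back of $\tau_{2j}(M,\cF)$ to $BG^\delta$ is $\cT^\delta_{2j}(M,\cF)$.
\end{lem}
\proof
It suffices to compare the classes on a compact manifold $B$ with a homomorphism
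$\rho:\pi_1(B)\to G$. A vertical metric on $\tilde B\times_\rho M$ is an equivariant map
$g:\tilde B\to\Met(M)$. For the flat horizontal distribution the torsion form lifts to $g^*T$.
Triangulate $B$, and choose an equivariant map $v\mapsto f_v$ from the vertices of $\tilde B$
to $G$. Let $g':\tilde B\to\Met(M)$ be affine on simplices with $g'(v)=w(f_v)g_0$.
Integration of $g'^*T_{2j}$ over simplices gives a cocycle on $B$ which represents
$\rho^*\cT^\delta_{2j}(M,\cF)$ by definition. The linear homotopy from $g$ to $g'$ is
equivariant. By Stokes' formula $g^*T_{2j}$ gives a cohomologous cocycle. \hB

Let $B\Gamma_n^+\to BGL_n^+(\R)$ classify the normal bundles of co-oriented smooth Haefliger
structures of codimension $n$. Its homotopy fibre is $n$-connected \cite{haefliger}.
A lift to $B\Gamma_n^+$ of the classifying map of a vector bundle will be called a
{\em Haefliger structure} on that bundle.

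\begin{lem}\label{flat}
Let $E\to B$ be classified by $e:B\to BG$, and assume that its vertical tangent bundle has a
Haefliger structure. Then every polynomial relation among the $\cT^\delta_{2j}(M,\cF)$ also
holds among the classes $e^*\tau_{2j}(M,\cF)$.
\end{lem}
\proof
Let ${\cal H}$ be the space of Haefliger structures on $TM$. The Mather--Thurston
theorem \cite{thurston}, in the equivariant form of Nariman \cite{nariman}, Thm.~2.3, states
that the homotopy fibre of $BG^\delta\to BG$ maps to ${\cal H}$ by a $G$-equivariant homology
isomorphism. Thus $BG^\delta\to BG$ factors over a homology isomorphism to the Borel
construction ${\cal H}_{hG}$. By assumption $e$ lifts to ${\cal H}_{hG}$.
So every class in $H^*(BG,\R)$ which vanishes on $BG^\delta$ vanishes on $B$.
Now apply Lemma \ref{compare}. \hB

This way of passing to flat bundles is taken from \cite{nariman}.

\section{Lie algebra cohomology classes of $\cX(M)$}

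In this section we prove Theorem \ref{lie}. Put $h_X:=\frac{d}{dt}_{|t=0}w({\rm e}^{tX})g_0$.
By \cite{bunke97}, Lemma 3.1, the class $\cD_*\cT_{2j}(M,\cF)$ is represented by a multiple of
$$\omega(X_1,\dots,X_{2j}):=T_{2j}(h_{X_1},\dots,h_{X_{2j}})\ .$$

Let $B$ be a manifold, $f:B\to G$ a smooth map, and
$\theta:=f^{-1}df\in\Omega^1(B,\cX(M))$. Then $d\theta(v,v')=[\theta(v),\theta(v')]$.
We equip the trivial $M$-bundle over $B\times[0,1]$ with the constant metric $g_0$, the
pull-back of $F$, and the horizontal lifts
$$v\mapsto v-s\,\theta(v)\ ,\qquad \partial_s\mapsto\partial_s\qquad(v\in TB,\ s\in[0,1])\ .$$
Let $\hat T$ be the component of degree $2j$ of its torsion form. It is closed.
For $s=0$ the family is a product, so $\hat T$ restricts to zero.
For $s=1$ the map $(y,p)\mapsto(y,f(y)p)$ identifies the family with the pull-back of
$\Met(M)\times M$ along $y\mapsto w(f(y))g_0$, and locally over $B$ it identifies the flat
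bundles as well. Since $T$ is invariant, $\hat T$ restricts there to $\omega(\theta,\dots,\theta)$.
Hence
\begin{equation}\label{trans}
\omega(\theta,\dots,\theta)=d\int_0^1(\iota_{\partial_s}\hat T)\,ds\ .
\end{equation}

The two tensors in Fact \ref{local} are given by
$$v\mapsto-s\,{\cal L}_{\theta(v)}g_0\ ,\qquad\partial_s\mapsto0\ ,$$
and, up to a common sign, by
$$(v,v')\mapsto(s^2-s)[\theta(v),\theta(v')]\ ,\qquad(\partial_s,v)\mapsto-\theta(v)\ .$$
They involve only the values of $\theta$. So there are alternating $(2j-1)$-forms
$\upsilon_s$ on $\cX(M)$, independent of $B$ and $f$, such that
$\iota_{\partial_s}\hat T=\upsilon_s(\theta,\dots,\theta)$. By Duhamel's formula $\upsilon_s$ is
polynomial in $s$, of degree bounded in terms of $j$. The same formula shows that the
integral over $t\in[1/k,k]$ in the definition of the torsion form gives a continuous multilinear
form on $\cX(M)$. Thus $\upsilon_s$ is a pointwise limit of continuous multilinear forms on a
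Fr\'echet space, and it is continuous by the Banach--Steinhaus theorem.

Put $\upsilon:=\int_0^1\upsilon_s\,ds$. Take
$f(t_1,\dots,t_{2j}):={\rm e}^{t_1X_1}\cdots{\rm e}^{t_{2j}X_{2j}}$ and evaluate (\ref{trans}) at the origin.
Using $d\theta(v,v')=[\theta(v),\theta(v')]$ we obtain $\omega=\pm d\upsilon$ in the
complex of continuous Lie algebra cochains. This proves Theorem \ref{lie}. \hB

\section{Sections over projective spaces}

Define $\psi_k:B_N\to B_N$ by $[z_0:\dots:z_N]\mapsto[z_0^k:\dots:z_N^k]$, so that
$\psi_k^*x=kx$. We use these maps to kill obstructions, a device familiar from the
localisation of spaces. The next lemma says that this works in all degrees, under
a condition on the fibre alone, provided that $x$ is torsion on the total space.

\begin{lem}\label{kill}
Let $(X,X')\to B_N$ be a pair of fibrations whose fibre $(C,C')$ is homotopy equivalent to a
CW pair of dimension at most $d$. Assume that the image of $x$ in $H^2(X,\Z)$ is torsion.
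Let $\Xi\to X$ be a fibration with connected simple fibre $Z$ and with a section over $X'$.
Assume that for all $i\ge1$, with local coefficients,
$$H^{i+1}(C,C';\pi_iZ)=0\quad\mbox{and}\quad H^i(C,C';\pi_iZ)\mbox{ is a torsion group.}$$
If $2N'+d\le2N$, then there is $k\ge1$ such that after pull-back along $\psi_k:B_{N'}\to B_N$
the section extends over the whole total space.
\end{lem}
\proof
The hypotheses are preserved by pull-back along $\psi_k:B_N\to B_N$.
Suppose that the section has been extended over the relative $i$-skeleton, where
$i+1\le2N$. Put $\Pi:=\pi_iZ$, and let $o\in H^{i+1}(X,X';\Pi)$ be the next obstruction.

Let $\tilde X\to X$ be the circle bundle induced from the Hopf bundle. Then $\tilde X$ fibres over
$S^{2N+1}$ with fibre $C$. By the Wang sequence the restriction
$H^q(\tilde X,\tilde X';\Pi)\to H^q(C,C';\Pi)$ is injective for $q\le2N$.
In the Gysin sequence
$$H^i(\tilde X,\tilde X';\Pi)\to H^{i-1}(X,X';\Pi)\stackrel{x}{\to}H^{i+1}(X,X';\Pi)\to
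H^{i+1}(\tilde X,\tilde X';\Pi)$$
the first group is therefore torsion and the last one is zero. So $o=xy$ for some $y$.
Choose $c\ge1$ with $cx=0$ in $H^2(X,\Z)$. Then $cy$ lies in the kernel of multiplication by $x$,
which is a torsion group. Hence $ky=0$ for some $k\ge1$, and
$$\psi_k^*o=kx\cdot\psi_k^*y=x\cdot\psi_k^*(ky)=0\ .$$
After pull-back along $\psi_k$ we thus get a section over the relative $(i+1)$-skeleton.
Finitely many such steps give a section over the relative $2N$-skeleton. This suffices,
because the part over $B_{N'}$ has relative homotopy dimension at most $2N'+d$. \hB

For a space $C$ with an action of $S^1$ we put
$$C(\ell,N):=\psi_\ell^*(S^{2N+1}\times_{S^1}C)\to B_N\ .$$
Pull-back along $\psi_k:B_{N'}\to B_N$ turns $C(\ell,N)$ into $C(k\ell,N')$. We call this
operation a {\em refinement}. All our constructions will be available for every $N$, with
some $\ell$ depending on $N$, and $d$ will be independent of $N$. So after finitely
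many applications of Lemma \ref{kill} we can still prescribe $N$.

Let $O_c$ be the circle on which $t\in S^1$ acts by multiplication by $t^c$.
Then $O_c(\ell,N)=S_{c\ell}$, and $c\ell x$ vanishes on this space.
Hence $x$ is torsion on $C(\ell,N)$ whenever $C$ has an equivariant map to some $O_c$, $c\ge1$.

\begin{lem}\label{sphere}
Let $n\ge3$, and let $Y_c$ be the sphere bundle of an oriented $S^1$-vector bundle of rank $n$
over $O_c$. Let $Y_c(\ell,N)$ carry a flat hermitean bundle with holonomy $u$ along $O_c$. Then
$$\tau_{2j}(Y_c(\ell,N))=2\kappa_j\lambda_j(u)(c\ell x)^j\ .$$
\end{lem}
\proof
The flat bundle comes from $O_c(\ell,N)$, since $S^{n-1}$ is simply connected, and it extends to
all larger $N$. As $\psi_k^*$ is injective on $H^{2j}(B_N,\R)$, we may increase $N$ and then refine.
Apply Lemma \ref{kill} with $C=O_c$ and $C'=\emptyset$ to the oriented frame bundle of the vector bundle.
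The hypothesis holds because $\pi_1SO(n)$ is finite. So we may assume that the vector bundle
over $O_c(\ell,N)$ is trivial. Now use (\ref{product}) and Lemma \ref{circle}. \hB

\section{Embeddings of a knot complement}

From now on $n\ge5$. Fix $m\ge1$ and put $a:=m+1$, $b:=2m+1$. These numbers are coprime and
congruent to $1$ modulo $m$. Let $S^1$ act on $\C^2$ by $t(z_1,z_2):=(t^az_1,t^bz_2)$.
The polynomial $z_1^b-z_2^a$ vanishes on a single free orbit in $S^3$, the torus knot of type
$(a,b)$. Let $K\subset S^3$ be the complement of an open invariant tubular neighbourhood of this
orbit. The map
$$\phi:K\to O_{ab}\ ,\qquad\phi(z):=\frac{z_1^b-z_2^a}{|z_1^b-z_2^a|}\ ,$$
is equivariant, and it induces the abelianisation $\pi_1(K)\to\Z$.
The orbits in $K$ are free, except for one copy of $O_a$ and one of $O_b$.
On an orbit $O_c$ the map $\phi$ has degree $ab/c$, which is congruent to $1$ modulo $m$.

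Put $\Lambda:=\Z[t,t^{-1}]$. Let $C_*(\phi)$ be the cellular chain complex over $\Lambda$ of the
mapping cone of the lift of $\phi$ to the infinite cyclic coverings.

\begin{lem}\label{knot}
The complex $C_*(\phi)\otimes_\Lambda\Z[\Z/m]$ is acyclic and has trivial Whitehead torsion.
In particular $\phi$ and its lift to the $m$-fold cyclic coverings are homology isomorphisms.
\end{lem}
\proof
The only homology of $C_*(\phi)$ is the Alexander module of the knot, in degree two.
For a torus knot this module is $\Lambda/(\alpha)$, where
$$\alpha(t)=\frac{(t^{ab}-1)(t-1)}{(t^a-1)(t^b-1)}\ .$$
So $C_*(\phi)$ is chain homotopy equivalent to $\Lambda\stackrel{\alpha}{\to}\Lambda$.
The equivalence is simple, because $Wh(\Z)=0$. We have $\alpha(1)=1$. At every other $m$-th root
of unity $\alpha$ has the value $1$ as well, since $a\equiv b\equiv1$ modulo $m$.
Hence $\alpha=1$ in $\Z[\Z/m]$. \hB

Let $P:=K\times D^{n-3}$ with rounded corners, where $S^1$ acts trivially on the disc.
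We also write $\phi$ for the map $P\to K\to O_{ab}$.
The manifold $P$ has a handle decomposition with handles of index at most two. Put $Q:=\inter P$.

Let $U$ be a connected oriented $n$-manifold without boundary.
We write $\Conf_r$ for ordered configuration spaces, a bar for the Fulton--MacPherson
compactification, and ${\it fr}$ for configurations with a frame at each point.
We need the following results of embedding calculus.

\begin{fact}\label{tower}
There is a tower $\Emb(Q,U)\to\dots\to\cE_2\to\cE_1$ with the following properties.
The tower and the descriptions in {\rm 2} and {\rm 3} are natural with respect to the topological group $\Diff(Q)$.
\begin{enumerate}
\item The map $\Emb(Q,U)\to\cE_r$ is $(r(n-4)-1)$-connected.
\item $\cE_1$ is the space of bundle maps $TQ\to TU$ which are isomorphisms on fibres.
\item For $r\ge2$ a point of $\cE_{r-1}$ determines a commutative square of spaces with an
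action of $GL_n(\R)\wr\Sigma_r$,
$$\begin{array}{ccc}
\partial\,\overline{\Conf}{}^{\it fr}_r(Q)&\longrightarrow&\Conf^{\it fr}_r(U)\\
\downarrow&&\downarrow\\
\overline{\Conf}{}^{\it fr}_r(Q)&\longrightarrow&
\mathop{\rm holim}\limits_{S\subsetneq\{1,\dots,r\}}\Conf^{\it fr}_S(U)\ ,
\end{array}$$
and $\cE_r$ is equivalent to the space of such points together with an equivariant diagonal lift in the
square. On the one-element sets $S$ the lower map is given by the bundle map in {\rm 2}.
The homotopy fibre $Z_r$ of the right vertical map is $(r-1)(n-2)$-connected.
\end{enumerate}
\end{fact}

The tower and its layers are due to Weiss \cite{weiss}. The first assertion is \cite{gw}, Cor.~2.5, for
handle dimension two; it rests on \cite{gk}. For the action of the topological group see
\cite{bw} and \cite{turchin}. For the square and its naturality see \cite{kk1}, Rem.~5.11 and
Prop.~5.12, where the boundary is modelled by the homotopy link of the diagonal.

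\begin{prop}\label{embed}
Let $\gamma\in\pi_1(U)$ satisfy $\gamma^m=1$. For every $N$ there are $\ell\ge1$ and a smooth
fibrewise embedding $P(\ell,N)\to B_N\times U$ which induces on a fibre, up to conjugation, the homomorphism
$\pi_1(P)\stackrel{\phi_*}{\to}\Z\to\pi_1(U)$, $1\mapsto\gamma$.
\end{prop}
\proof
We construct sections of $\cE_r(\ell,N)\to B_N$ by induction on $r$, refining at each step.

Let $\ell$ be divisible by $m$. Then $1\mapsto\gamma$ defines a homomorphism
$\pi_1(O_{ab}(\ell,N))=\Z/ab\ell\to\pi_1(U)$, and hence a map $O_{ab}(\ell,N)\to B\pi_1(U)$.
The homotopy fibre of $U\to B\pi_1(U)$ is simply connected. By Lemma \ref{kill} with $C=O_{ab}$
we obtain, after refinement, a lift $g:O_{ab}(\ell,N)\to U$.
The oriented isomorphisms from the vertical tangent bundle of $Q(\ell,N)$ to $(g\phi)^*TU$ are the
sections of a bundle with fibre $GL_n^+(\R)$. Its structure group is connected, so the
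coefficient systems are constant. Since $Q$ has the homology of a circle and $\pi_1GL^+_n(\R)$ is finite,
Lemma \ref{kill} applies. This gives a section of $\cE_1(\ell,N)$.

Let $r\ge2$, and let a section of $\cE_{r-1}(\ell,N)$ be given which lifts this one. Put
$$(C,C'):=(\overline{\Conf}_r(Q)/\Sigma_r,\ \partial\,\overline{\Conf}_r(Q)/\Sigma_r)\ .$$
Divide the square in Fact \ref{tower} by the group action. We see that a lift of the section to
$\cE_r(\ell,N)$ amounts to an extension over $C(\ell,N)$ of a given section over $C'(\ell,N)$,
in a fibration with fibre $Z_r$. The map $\{p_1,\dots,p_r\}\mapsto\phi(p_1)\cdots\phi(p_r)$ is an
equivariant map $C\to O_{rab}$, so $x$ is torsion on $C(\ell,N)$. We claim that for
$\Pi:=\pi_iZ_r$
\begin{equation}\label{vanish}
H^q(C,C';\Pi)=0\qquad\mbox{for }q>r\ .
\end{equation}
If $\Pi\not=0$, then $i\ge(r-1)(n-2)+1>r$. So (\ref{vanish}) implies the hypothesis of
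Lemma \ref{kill}, and the lift exists after refinement.

We prove the claim. The space $Z_r$ is simply connected, and $\pi_1\Conf_r(U)=\pi_1(U)^r$.
So the Borel construction of the lower right corner of the square has fundamental group
$\pi_1(U)\wr\Sigma_r$, and $\Pi$ is induced from a $\Sigma_r$-equivariant local system on $U^r$ via
$$\overline{\Conf}_r(Q)\to Q^r\stackrel{\phi^r}{\to}(S^1)^r\stackrel{g^r}{\to}U^r\ .$$
As $\gamma^m=1$, the system on $(S^1)^r$ is given by a module over $(\Z/m)^r$.
Let $\Delta$ denote fat diagonals. By excision
$$H^*(C,C';\Pi)\cong H^*_{\Sigma_r}(Q^r,\Delta;\Pi)\ .$$
Every intersection of diagonals $\{p_i=p_k\}$ in $Q^r$ is a copy of some $Q^s$, and it is mapped by $\phi^s$
to the corresponding $(S^1)^s$. By Lemma \ref{knot} and the K\"unneth formula, $\phi^s$ induces a
homology isomorphism of the $(\Z/m)^s$-coverings. It therefore induces an isomorphism in cohomology
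with coefficients in any $(\Z/m)^s$-module. By Mayer--Vietoris,
$(Q^r,\Delta)\to((S^1)^r,\Delta)$ is an isomorphism in cohomology with coefficients $\Pi$, and thus
also in equivariant cohomology. Finally $H^q_{\Sigma_r}((S^1)^r,\Delta;\Pi)=0$ for $q>r$, because
$(S^1)^r\setminus\Delta$ is an $r$-manifold on which $\Sigma_r$ acts freely. This proves (\ref{vanish}).

Now fix $N$ and choose $r$ with $r(n-4)-1\ge2N$. Then a section of $\cE_r(\ell,N)$ lifts up to
homotopy to $\Emb(Q,U)(\ell,N)$. We restrict the resulting embeddings to an invariant copy of
$P$ in $Q$ and approximate the family by a smooth one. \hB

\section{Computations in dimension at least five}

Let $V:=\C^2\oplus\R^{n-4}$, with the above action on $\C^2$ and the trivial action on $\R^{n-4}$.
Put $Y:=O_{ab}\times S(V)$. Regard $D^{n-3}$ as the ball of radius $1/2$ in $\R\times\R^{n-4}$. Then
$$(z,\sigma,v)\mapsto\big({\rm e}^{i\sigma}\phi(z),\ (\sqrt{1-|v|^2}\,z,\,v)\big)$$
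is an equivariant embedding $P\to Y$ of codimension zero. Its composition with $Y\to O_{ab}$ is
equivariantly homotopic to $\phi$.

Let $U\subset M$ be open and connected, and let $\gamma\in\pi_1(U)$ satisfy $\gamma^m=1$.
Let $u$ be the holonomy of $F$ along $\gamma$. Choose an embedding as in Proposition \ref{embed}, with $\ell$
divisible by $m$. We define a smooth bundle over $B_N$ by
$$E:=\big(B_N\times M\setminus\inter P(\ell,N)\big)\ \cup_{\partial P(\ell,N)}\
(Y\setminus\inter P)(\ell,N)\ .$$
Since $m$ divides $\ell$, there is a flat hermitean bundle on $Y(\ell,N)$ with holonomy $u$ along $O_{ab}$.
On $P(\ell,N)$ it is isomorphic to the pull-back of $F$, because this is true on a fibre and
$\pi_1(P)\to\pi_1(P(\ell,N))$ is surjective. Gluing gives a flat hermitean bundle $F_E$ on $E$.

\begin{lem}\label{fibre}
The fibre $M'$ of $E$ admits a diffeomorphism to $M$ under which $F_E$ corresponds to $F$.
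\end{lem}
\proof
Form the cobordism
$$W:=M\times[0,1]\ \cup_P\ O_{ab}\times D(V)$$
from $M$ to $M'$ by gluing along $P\subset M\times\{1\}$ and $P\subset Y$. Put $\pi:=\pi_1(M)$.
The manifold $P$ has a spine of codimension at least three. So $\pi_1(\partial P)=\pi_1(P)$, and
removing $\inter P$ changes the fundamental group of neither $M$ nor $Y$.
By van Kampen's theorem both $\pi_1(M')$ and $\pi_1(W)$ are the push-out of
$\pi\leftarrow\pi_1(P)\to\Z$. The right map is surjective and the left one factors through it,
so this push-out is $\pi$. Thus $M\setminus\inter P$, $M$, $M'$ and $W$ all have the same
fundamental group.

By excision the chain complex of $(W,M)$ over $\Z[\pi]$ is $C_*(\phi)\otimes_\Lambda\Z[\pi]$,
where $t$ acts as $\gamma$. By Lemma \ref{knot} the inclusion $M\to W$ is a simple homotopy
equivalence. By duality $M'\to W$ is a homotopy equivalence. Since $\dim W\ge6$, the $s$-cobordism
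theorem gives a diffeomorphism $M'\cong M$ compatible with the identifications of fundamental groups.
It identifies the flat bundles, because they agree on $M\setminus\inter P$. \hB

As $B_N$ is simply connected, $E$ is therefore a bundle with fibre $M$ and structure group $G$.

\begin{lem}\label{haef}
After refinement the vertical tangent bundle of $E$ has a Haefliger structure which on
$B_N\times M\setminus\inter P(\ell,N)$ is given by the horizontal foliation.
\end{lem}
\proof
We must extend the structure over $(Y\setminus\inter P)(\ell,N)$. Apply Lemma \ref{kill} to
$(C,C')=(Y\setminus\inter P,\partial P)$. This pair has dimension $n$ and maps equivariantly to
$O_{ab}$, and the homotopy fibre of $B\Gamma_n^+\to BGL_n^+(\R)$ is $n$-connected. \hB

Next we compute $\tau(E,F_E)$. We omit $(\ell,N)$ from the notation.
Let $DP=\partial(K\times D^{n-2})$ be the double of $P$. Lemma \ref{glue} gives
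$$\tau(E)+\tau(DP)=\tau(B_N\times M)+\tau(Y)=\tau(Y)\ .$$
The orbit space of $K$ is a disc with two cone points. An arc separating these points cuts $K$
along an annulus $O_1\times[0,1]$ into invariant tubular neighbourhoods $K_a$, $K_b$ of $O_a$, $O_b$.
Put $Y_c:=\partial(K_c\times D^{n-2})$ for $c=a,b$. Then $DP$ is obtained from $Y_a$ and $Y_b$ by
removing $O_1\times[0,1]\times D^{n-2}\cong O_1\times D^{n-1}$ from both and gluing the boundaries.
The double of $O_1\times D^{n-1}$ is $Y_1:=O_1\times S^{n-1}$. A second application of Lemma \ref{glue} gives
$$\tau(DP)+\tau(Y_1)=\tau(Y_a)+\tau(Y_b)\ .$$
The manifolds $Y$, $Y_a$, $Y_b$, $Y_1$ are of the form considered in Lemma \ref{sphere}, with
$c=ab,a,b,1$. All flat bundles are induced from $O_{ab}(\ell,N)$, so the holonomy along $O_c$
is $u^{ab/c}=u$ in each case. Since $(ab)^j-a^j-b^j+1=(a^j-1)(b^j-1)$, we obtain:

\begin{lem}\label{value}
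$\quad\tau_{2j}(E,F_E)=2\kappa_j\,(a^j-1)(b^j-1)\,\lambda_j(u)\,(\ell x)^j$.
\end{lem}

\noindent{\it Proof of Theorem \ref{main}.}\quad
For $\gamma\in\pi_1(M)$ write $\lambda_j(\gamma)$ for $\lambda_j$ of its holonomy.
For every $j\in J(\cF)$ there is an element of finite order on which $\lambda_j$ is non-zero.
Indeed, for even $j$ we have $\lambda_j(1)=\pm{\rm rank}(F)\,\zeta(j+1)$. For odd $j$ choose $\gamma$ of finite
order with $\chi_F(\gamma)\notin\R$. M\"obius inversion of the absolutely convergent series gives
$$\sum_{k\ge1}\frac{\mu(k)}{k^{j+1}}\,\lambda_j(\gamma^k)=\pm\,{\rm Im}\,\chi_F(\gamma)\not=0\ ,$$
so some power of $\gamma$ has the required property.

Let $j_1<\dots<j_s$ be elements of $J(\cF)$, and let $R$ be a real polynomial with
$R(\cT^\delta_{2j_1},\dots,\cT^\delta_{2j_s})=0$. Choose $\gamma_i$ of finite order $m_i$ with
$\lambda_{j_i}(\gamma_i)\not=0$. A loop representing $\gamma_i$ extends to a map of the
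two-complex $S^1\cup_{m_i}D^2$ to $M$. Since $n\ge5$, general position makes the images of these $s$ maps
disjoint. Let $U_1,\dots,U_s$ be disjoint connected open neighbourhoods of the images. Then
$\gamma_i$ comes from an element of $\pi_1(U_i)$ whose $m_i$-th power is trivial.

Choose $N$ at least as large as the degree of $R$, where the $k$-th variable has weight $j_k$.
Over $(B_N)^s$ we modify the trivial $M$-bundle $s$ times. The $i$-th modification is the above one for
$(U_i,\gamma_i,m_i)$, pulled back from the $i$-th factor. Let $E$ be the resulting bundle.
The modifications take place in disjoint open sets, so the proofs of Lemmas \ref{fibre} and
\ref{haef} apply to all of them at once. Thus $E$ has fibre $(M,F)$, and its vertical tangent bundle
has a Haefliger structure. By Lemma \ref{glue} the contributions to $\tau$ add up, and Lemma \ref{value} gives
$$\tau_{2j}(E,F_E)=q_j:=\sum_{i=1}^sc_{i,j}\,x_i^j\ ,\qquad c_{i,j_i}\not=0\ ,$$
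where $x_i$ is the generator of the $i$-th factor. By Lemma \ref{flat} we have
$R(q_{j_1},\dots,q_{j_s})=0$ in $H^*((B_N)^s,\R)$. By the choice of $N$ this identity holds in
$\R[x_1,\dots,x_s]$.

In the Jacobian determinant $\det(\partial q_{j_k}/\partial x_i)$ different permutations contribute
different monomials. The identity contributes $\prod_ij_i\,c_{i,j_i}x_i^{j_i-1}\not=0$.
Hence the $q_{j_k}$ are algebraically independent, and $R=0$. The assertion on continuous
classes follows, since $H^*_c(G,\R)\to H^*(G^\delta,\R)$ is a ring homomorphism. \hB

Let $\Diff_\partial(D^n)$ be the group of diffeomorphisms of the disc which are the identity near the
boundary.

\begin{kor}\label{disc}
Let $n\ge5$ be odd and $k\ge1$. There is a bundle of $n$-discs over $S^{4k}$ with trivialised
boundary whose insertion into $S^{4k}\times M_1$ has $\tau_{4k}\not=0$ with trivial coefficients,
for every closed connected oriented $n$-manifold $M_1$. In particular
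$$\pi_{4k}(B\Diff_\partial(D^n))\otimes\Q\to\pi_{4k}(B\Diff(M_1))\otimes\Q$$
is non-zero.
\end{kor}
\proof
Take $M=S^1\times S^{n-1}$ with a non-trivial flat hermitean line bundle $F$, which is acyclic.
Carry out the construction with $m=1$ and $U$ the interior of a disc $D^n\subset M$.
The cobordism in Lemma \ref{fibre} is a product outside $U$, and the $h$-cobordism theorem relative to
$\partial D^n$ shows that $E$ comes from a map of $B_N$ to $X:=B\Diff_\partial(D^n)^0$.
By Lemma \ref{value} the pull-back of $\tau_{4k}(M,\cF)$ to $X$ is non-zero.

Juxtaposition of discs makes $X$ a simply connected associative $H$-space. Its rational homology is
generated as a ring by spherical classes (\cite{mm}, Appendix). So $\tau_{4k}$ is non-zero on the fundamental
class of a product $S^{d_1}\times\dots\times S^{d_s}\to X$ of such classes, with $d_i\ge2$.
The corresponding bundle arises by modifications in $s$ disjoint discs. By Lemma \ref{glue} its class $\tau_{4k}$ is a sum
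of classes pulled back from the factors. Hence $s=1$.
By Lemma \ref{glue} again, $\tau$ does not change if we replace $(M,F)$ by $M_1$ with the trivial line bundle.
The last assertion follows from the naturality of $\tau$ under self-maps of $S^{4k}$. \hB

\section{Concluding remarks}\label{remarks}

\begin{enumerate}
\item The assumption $n\ge5$ in Theorem \ref{main} cannot be dropped. For the circle
$BG\simeq\C P^\infty$, so by Lemma \ref{compare} all $\cT^\delta_{2j}$ are multiples of powers of the Euler class.
For a closed hyperbolic three-manifold $G$ is contractible \cite{gabai}, so all
$\cT^\delta_{2j}$, $j\ge1$, vanish. Acyclic $F$ exist on such a manifold if, for instance, it fibres over the circle.

\item In \cite{bunke98} Bunke defined analogous classes for $S^{2r-1}$ with trivial coefficients and
showed that they are non-trivial in degrees $4k\le2r$. Morita \cite{morita} proved that all powers of the
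Euler class of flat circle bundles are non-trivial, and Nariman \cite{nariman} made bundles coming from free torus
actions flat up to bordism. Combined with torsion formulas such as Lemma \ref{circle}, these results give
non-trivial classes in arbitrarily high degree on manifolds with suitable free circle actions.
In our construction the circle acts only on the pieces $P$ and $Y$.

\item Our surgery is a version of Hatcher's construction for the virtual bundle $(L^a-1)(L^b-1)$, with $L$ the
Hopf line bundle. See \cite{igusa} and \cite{goette} for that construction and its torsion, and \cite{gio} for finite
fundamental groups. There the dimension of the fibre has to grow with the dimension of the base.
Proposition \ref{embed} removes this restriction. The use of the coprime weights $a,b$ goes back to the
actions without fixed points of Conner and Floyd \cite{cf}.

\item Corollary \ref{disc} extends to all degrees the existence of the $K$-theory classes which Farrell and Hsiang
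\cite{fh} found in the concordance stable range. Krannich and Randal-Williams \cite{krw} obtain
these classes in degrees below $\frac32(n-1)-7$, and Ebert \cite{ebert} treats their images in
$\pi_*(B\Diff(M_1))$ in the stable range. Infinite families of non-zero classes in
$\pi_*(B\Diff_\partial(D^n))\otimes\Q$, detected by topological Pontryagin classes instead of torsion, were found by
Krannich and Kupers \cite{kk2}. The algebraic independence of those classes in a fixed dimension, due to
Galatius and Randal-Williams \cite{grw}, is the model for the statement of Theorem \ref{main}.

\item One case remains open for $n\ge5$. When is $\cT_{4k+2}(M,\cF)$ non-trivial if $\chi_F$ is real on all
elements of finite order, but not on all of $\pi_1(M)$?
\end{enumerate}

\end{document}
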